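\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\def\Z{{\mathbb Z}} \def\R{{\mathbb R}}
\DeclareMathOperator{\lk}{lk} \DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\dist}{dist} \DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Int}{Int} \DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\supp}{supp} \DeclareMathOperator{\Cone}{Cone}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{How many simplices does an embedding need?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the lowest dimension the result of this paper reads as follows.

{\it Every 3-complex with $N$ simplices that embeds into $\R^6$ has a linearly embeddable subdivision with $2^{O(N^2)}$ simplices. For some such complexes $2^{\Omega(N^2)}$ simplices are necessary.}

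We prove the same for $k$-complexes in $\R^d$ whenever $3(k+1)/2\le d\le 2k$, and also for bilipschitz distortion. For $d=2k$ this closes the gap between the bounds $2^{\Omega(N)}$ and $O(e^{N^{4+\varepsilon}})$ of Freedman--Krushkal. The upper bound comes from a version of the Haefliger--Weber embedding theorem with polynomial estimates.
\end{abstract}

\noindent
{\em MSC 2020}: 57Q35, 57K45, 55S91, 53C23, 68U05.

\noindent
{\em Keywords:} refinement complexity, intrinsic linking, finger move, deleted product, metastable range.

\section{Introduction and main results}\label{s:intro}

First we recall the problem and the known estimates (Theorem \ref{t:fk}). The answer (Theorem \ref{t:main}) is then split into an intrinsic linking result (Theorem \ref{t:link}) and two results on the deleted product (Theorems \ref{t:weber} and \ref{t:lip}).

By a {\bf $k$-complex} we mean a finite simplicial complex of dimension at most $k$, where $k\ge1$. A complex with vertex set $V$ is regarded as a subset of $\R^V$, the vertices being the basis vectors. It carries the Euclidean metric of $\R^V$. Constants hidden in $O,\Omega,\Theta$ depend only on the dimensions $k,d$.

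The {\bf refinement complexity} $\rc_d K$ is the least number of simplices in a subdivision of $K$ that has a simplexwise linear embedding into $\R^d$. The {\bf distortion} $\dist_d K$ is the infimum of $\Lip f\cdot\Lip f^{-1}$ over all embeddings $f:K\to\R^d$. Let $R_{k,d}(N)$ and $D_{k,d}(N)$ be the maxima of $\rc_d K$ and of $\dist_d K$ over $k$-complexes that have at most $N$ simplices and embed piecewise linearly (PL) into $\R^d$.

If $d>2k$, then by general position no subdivision is needed. For $k<d\le2k$, $k\ge2$, no fixed number of barycentric subdivisions suffices \cite{BS92}.

\begin{theorem}[Freedman--Krushkal; \cite{FK14}]\label{t:fk}
For fixed $k\ge3$ and $\varepsilon>0$ the function $R_{k,2k}(N)$ is at least $2^{\Omega(N)}$ and at most a constant times $e^{N^{4+\varepsilon}}$.
\end{theorem}

Freedman and Krushkal raised the question of the growth rate of such complexity functions. We answer it in the whole {\it metastable range} $2d\ge3k+3$. In this range embeddability can be recognized in polynomial time \cite{CKV}, but the algorithm does not produce an embedding.

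\begin{theorem}[proved in \S\ref{s:link}]\label{t:main}
If $3(k+1)/2\le d\le2k$, then
$$R_{k,d}(N)=2^{\Theta(N^2)}\qquad\text{and}\qquad D_{k,d}(N)=2^{\Theta(N^2)}.$$
The lower bounds are attained by complexes in which every vertex lies in $O(1)$ simplices.
\end{theorem}

So neither bound of Theorem \ref{t:fk} is sharp. For $d<2k$ we know of no earlier explicit upper bound. The lower bound is forced by one linking number.

\begin{theorem}[proved in \S\ref{s:link}]\label{t:link}
Let $k+3\le d\le 2k$. For every $n\ge1$ there is a $k$-complex $K_n$ containing disjoint subcomplexes $\Sigma\cong S^{d-k-1}$ and $\Sigma'\cong S^k$ such that

$\bullet$ $K_n$ has $O(n)$ simplices, while $\Sigma$, $\Sigma'$ and each vertex star have $O(1)$ simplices;

$\bullet$ $K_n$ PL embeds into $\R^d$;

$\bullet$ for every embedding $f:K_n\to\R^d$ the linking number $\lk(f\Sigma,f\Sigma')$ is an odd multiple of $2^{n^2}$.
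\end{theorem}

The {\bf deleted product} $\widetilde K$ is the union of the cells $\sigma\times\tau$ over all pairs of disjoint simplices of $K$. A map $\widetilde K\to S^{d-1}$ is {\bf equivariant} if exchanging the factors changes its sign. An embedding $f:K\to\R^d$ gives the equivariant {\it Gauss map} $(x,y)\mapsto\frac{f(x)-f(y)}{|f(x)-f(y)|}$. Let $\Lambda_d K$ be the infimum of $\Lambda\ge1$ for which some equivariant map $\widetilde K\to S^{d-1}$ is $\Lambda$-Lipschitz on every cell.

\begin{theorem}[proved in \S\ref{s:weber}]\label{t:weber}
Let $2d\ge3k+3$, and let $K$ be a $k$-complex with $N\ge2$ simplices and finite $\Lambda_d K$. Then some subdivision of $K$ with $(N\Lambda_d K)^{O(1)}$ simplices has a simplexwise linear embedding into $\R^d$, whose distortion as a map of $K$ is $(N\Lambda_d K)^{O(1)}$.
\end{theorem}

\begin{theorem}[proved in \S\ref{s:lip}]\label{t:lip}
Let $d\ge k+2$, and let $K$ be a $k$-complex with $N$ simplices. If there is an equivariant map $\widetilde K\to S^{d-1}$, then $\Lambda_d K\le2^{O(N^2)}$.
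\end{theorem}

The proofs also compare these quantities for each individual complex.

\begin{corollary}[proved in \S\ref{s:lip}]\label{c:equiv}
Let $2d\ge3k+3$, and let $K$ be a $k$-complex with $N\ge2$ simplices embeddable into $\R^d$. Then each of the numbers $\rc_d K$, $N\dist_d K$, $N\Lambda_d K$ is bounded by a power of any other one, with an exponent depending only on $k,d$.
\end{corollary}

\subsection*{Open problems}

\begin{problem}
Let $2d\ge3k+4$. Are two isotopic PL embeddings of a $k$-complex into $\R^d$, each linear on a subdivision with at most $N$ simplices, joined by a PL isotopy with $2^{O(N^2)}$ simplices?
\end{problem}

We also leave open, for $2d\ge3k+3$, whether

$\bullet$ an embedding of an embeddable complex $K$ can be computed in time polynomial in $\rc_d K$;

$\bullet$ an embedding of thickness $2^{-O(N^2)}$ in the sense of \cite{FK14} always exists. (That notion involves smoothly embedded simplices, while our embeddings are PL.)

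\subsection*{Relation to earlier work}

\begin{remark}
(a) Our starting point is the paper of Karasev and Skopenkov \cite{KS}. They show that the odd linking number in a lemma of Segal and Spie\.z can be given any odd absolute value by an almost embedding. Their idea is to treat linking numbers as an integer cochain on the deleted product, and to adjust this cochain by finger moves or by degree modifications on single cells \cite[Lemmas 2.1 and 3.3]{KS}. (Finger moves themselves go back to van Kampen.) We use this idea in both directions: in \S\ref{s:link} to realize huge linking numbers, and in \S\ref{s:lip} to make them as small as linear algebra permits.

(b) Doubling a linking number $n$ times by degree two attachments is the idea behind the lower bound in Theorem \ref{t:fk}; see \cite{KKM} for related estimates via Milnor invariants. The new point in Theorem \ref{t:link} is that one chain of $n$ doublings is used $n$ times.

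(c) Without the estimates, Theorem \ref{t:weber} is due to Weber \cite{We67}, following the smooth version of Haefliger; see the survey \cite{Sk06}. Weber's theorem is not used here. Instead we adapt to polyhedra the Gromov--Eliashberg method of {\it removal of singularities}, which corrects one coordinate at a time \cite{GE71}, \cite[\S2.1]{Gr86}, \cite{Sz82}; cf.\ \cite{Me}. The method takes only $d$ steps, which is why the estimate is polynomial.

(d) The proof of Theorem \ref{t:lip} uses the Lipschitz null-homotopies of \cite{CDMW} and a fiberwise version of the Borsuk--Spanier addition of maps to a sphere.
\end{remark}

\section{Proofs of Theorems \ref{t:main} and \ref{t:link}}\label{s:link}

\begin{proof}[Proof of Theorem \ref{t:main} modulo Theorems \ref{t:link}, \ref{t:weber} and \ref{t:lip}]
The assumptions imply that $k\ge3$ and $d\ge k+3$. The upper bounds follow from the existence of the Gauss map and Theorems \ref{t:lip} and \ref{t:weber}.

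For the lower bounds take $K_n$ with $n=\Theta(N)$. Up to sign, $\lk(f\Sigma,f\Sigma')$ is the degree of the Gauss map on $\Sigma\times\Sigma'$. Suppose that $f$ is linear on a subdivision with $R$ simplices. Then $f(x)-f(y)$ is affine on each of at most $R^2$ cells covering $\Sigma\times\Sigma'$. A generic ray from $0$ has at most one preimage in each cell. Hence $R^2\ge2^{n^2}$. If $f$ has distortion $D$, then the Gauss map is $O(D)$-Lipschitz on each of the $O(1)$ cells of $\Sigma\times\Sigma'$. Comparing volumes gives $2^{n^2}\le O(D^{d-1})$.
\end{proof}

In the rest of this section $p:=d-k$, so $3\le p\le k$. Let $F$ be the Segal--Spie\.z complex. Its vertices are $0,1,\ldots,d+2$. Its simplices are the sets of at most $k+1$ non-zero vertices, and the sets of at most $p+1$ vertices that contain $0$. Put
$$\Delta:=\{0,\ldots,p\},\quad v:=p+1,\quad\Delta':=\{p+2,\ldots,d+2\},\quad E:=v*\partial\Delta,\quad E':=v*\partial\Delta'.$$
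Thus $E\cup\Delta$ and $E'\cup\Delta'$ are a $p$-sphere and a $k$-sphere in $F$, meeting only at $v$.

\begin{lemma}[{\cite[Lemmas 1.1 and 1.4]{SS92}, see also \cite[Lemmas 3.1 and 1.3]{KS}}]\label{l:ss}
(a) Some PL map $F\to\R^d$ is injective except for one transversal double point of $\Int\Delta$ and $\Int\Delta'$.

(b) Under any embedding $F-\Int\Delta\to\R^d$ the spheres $\partial\Delta$ and $E'\cup\Delta'$ have odd linking number.
\end{lemma}

Part (b) is stated in \cite{KS} for PL maps that keep disjoint simplices disjoint. A close PL approximation of an embedding is such a map.

\smallskip
{\bf Construction of a $p$-complex $X$.} Take a M\"obius band in $\R^3\subset\R^4$. Add a cone over its boundary in the upper half-space, and a cone over its middle circle in the lower half-space. Let $W\subset\R^{p+2}$ be the $(p-2)$-fold suspension of the result. Then $W$ is a $(p-1)$-sphere with two $p$-cells $e,e'$ attached, the first with degree two and the second by a homeomorphism. Orient them so that $e+2e'$ is a cycle.

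Take copies $W_1,\ldots,W_n$ of $W$ and oriented $p$-spheres $U_1,\ldots,U_n,V_1,\ldots,V_n$. Form the oriented connected sum
$$\Delta\ \#\ U_1\#\cdots\#U_n\ \#\ W_1\#\cdots\#W_n\ \#\ V_1\#\cdots\#V_n.$$
Here each $W_i$ is joined to the preceding summand in its cell $e$, and to the next one in its cell $e'$. Together with $E$ this sum carries a $p$-cycle $M$. Its coefficient is $1$ on $E$, $\Delta$ and all $U_j$, and is
$$t:=2^n$$
on all $V_j$. Choose $p$-simplices $\alpha_j\subset U_j$ and $\beta_j\subset V_j$ away from the necks. Join $\partial\alpha_j$ to $\partial\beta_j$ by a tube $S^{p-1}\times[0,1]$, {\it keeping} $\alpha_j$ and $\beta_j$. Attach and orient the tube so that $G_j:=\alpha_j+\beta_j+(\text{tube})$ is a cycle. Let $X$ be the connected sum with these $n$ tubes added. Choose a $p$-simplex $\gamma_j$ in the $j$-th tube, and a $p$-simplex $\alpha_{n+1}$ in what remains of $\Delta$.

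\smallskip
{\bf Construction of a $k$-complex $Y$.} Take a $k$-simplex $\delta=\delta\times0\subset\Int\Delta'$ and build a tower over it:
$$Y:=\Delta'\ \cup\ \partial\delta\times[0,n]\ \cup\ \delta\times\{1,\ldots,n\}.$$
Put $S_0:=E'\cup\Delta'$ and $S_j:=\partial(\delta\times[j-1,j])$ for $1\le j\le n$. Orient these spheres and the floors $\gamma'_j:=\delta\times(j-1)$ so that $\gamma'_j$ has coefficient $1$ in $S_{j-1}$ and $-1$ in $S_j$. Choose a $k$-simplex $\alpha'_1\subset\Delta'-\delta$, oriented as in $S_0$. For $1\le j\le n$ choose distinct $k$-simplices $\beta'_j,\alpha'_{j+1}$ in the wall $\partial\delta\times[j-1,j]$, oriented as in $S_j$.

\smallskip
{\bf Construction of $K_n$.} Let $\widehat K$ be obtained from $F$ by replacing $\Delta$ with $X$ and $\Delta'$ with $Y$. Triangulate every summand, neck, tube and wall in a fixed way, without subdividing $\partial\Delta$ and $\partial\Delta'$. Call the following pairs of simplices {\it marked}:
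$$(\alpha_j,\alpha'_j)\ \text{ for }1\le j\le n+1,\qquad(\beta_j,\beta'_j)\text{ and }(\gamma_j,\gamma'_j)\ \text{ for }1\le j\le n.$$
For each marked pair subdivide both simplices by starring at their barycenters, and identify the two barycenters. The result is $K_n$. Put $\Sigma:=\partial\alpha_{n+1}$ and $\Sigma':=S_n$. The first property in Theorem \ref{t:link} holds because there are $O(n)$ pieces of bounded size, each meeting boundedly many others.

\begin{proof}[Proof that the linking number is an odd multiple of $2^{n^2}$]
Regard an embedding of $K_n$ as a map $f:\widehat K\to\R^d$. Take a $p$-chain $A$ and a $k$-chain $B$ such that the image of each misses the image of the boundary of the other. Let $A\cdot B$ be the degree of the Gauss map on $\partial(A\times B)$. This number is bilinear. It vanishes if $fA\cap fB=\emptyset$, or if both chains are cycles. If $B$ is a cycle, it equals $\pm\lk(f\partial A,fB)$.

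Let $A$ be $E$ or a $p$-simplex of $X$, and let $B$ be $E'$ or a $k$-simplex of $Y$. Then $A\cdot B$ is defined, and the only such numbers that can be non-zero are
$$\theta:=E\cdot E',\qquad x_j:=\alpha_j\cdot\alpha'_j,\qquad y_j:=\beta_j\cdot\beta'_j,\qquad z_j:=\gamma_j\cdot\gamma'_j.$$
The map $f$ embeds $F-\Int\Delta$. So $\theta=E\cdot S_0$ is odd by Lemma \ref{l:ss}.b. For $1\le j\le n$ we have
$$0=M\cdot S_0=\theta+x_1,\qquad 0=M\cdot S_j=ty_j+x_{j+1},$$
$$0=G_j\cdot S_{j-1}=x_j+z_j,\qquad 0=G_j\cdot S_j=y_j-z_j.$$
Hence $y_j=z_j=-x_j$ and $x_{j+1}=tx_j$. Therefore
$$\pm\lk(f\Sigma,f\Sigma')=\alpha_{n+1}\cdot S_n=x_{n+1}=-t^n\theta=-2^{n^2}\theta.\qedhere$$
\end{proof}

It remains to embed $K_n$. Call a PL map $f:\widehat K\to\R^d$ {\it good} if it is injective except for finitely many transversal double points, each between the interior of a $p$-simplex of $X$ and the interior of a $k$-simplex of $Y$. The numbers $\nu_f(\sigma\times\tau):=\sigma\cdot\tau$ count these points with signs. They form a top-dimensional cochain of the pair $(X,\partial\Delta)\times(Y,\partial\Delta')$. Its class $[\nu_f]$ lies in the top integer cohomology group of this pair, which is
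$$H^p(X,\partial\Delta)\otimes H^k(Y,\partial\Delta').$$

\begin{lemma}\label{l:finger}
If $f$ is good, then every cochain in the class $[\nu_f]$ equals $\nu_{f'}$ for some good map $f'$.
\end{lemma}

\begin{proof}
It suffices to add, with either sign, the coboundary of one relative $(d-1)$-cell. Let this cell be $\sigma\times\rho$, where $\dim\sigma=p$ and $\rho\not\subset\partial\Delta'$ is a $(k-1)$-simplex of $Y$. All simplices of $\widehat K$ containing $\rho$ lie in $Y$.

Take a small PL $p$-sphere around a generic point of $f\rho$, in the normal $(p+1)$-plane. It crosses the image of each $k$-simplex $\tau\supset\rho$ once, and meets nothing else. The signs of the crossings are the incidence numbers $[\tau:\rho]$, up to a common sign given by the orientation of the sphere. Join the sphere to $f(\Int\sigma)$ by a thin tube along an arc whose interior misses $f\widehat K$. Since the codimension is at least 3, this can be done for either orientation. The new map is good and has the required cochain. For a cell $\rho\times\tau$ with $\dim\tau=k$ exchange the roles of $X$ and $Y$.
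\end{proof}

\begin{lemma}\label{l:pinch}
Suppose that $f$ is good, and that $\nu_f$ is non-zero exactly on the marked pairs. Then $K_n$ PL embeds into $\R^d$.
\end{lemma}

\begin{proof}
Take an unmarked pair $\sigma,\tau$. The open set $\R^d-f(\widehat K-\Int\sigma-\Int\tau)$ is simply connected because $d-k\ge3$. It meets $f\sigma$ and $f\tau$ in connected submanifolds of dimensions $p,k\ge3$, whose intersection number is zero. By the Whitney lemma \cite[5.12]{RS72} a compactly supported isotopy of this open set moves the first submanifold off the second. Repeating this, we may assume that only marked pairs intersect.

Now take a marked pair $\sigma,\tau$; its images do intersect. We apply the coning trick of Penrose--Whitehead--Zeeman \cite{PWZ}. Choose arcs $a\subset\Int\sigma$ and $b\subset\Int\tau$ passing through all preimages of $f\sigma\cap f\tau$. Let $C$ be the cone over $fa\cup fb$ with a generic apex. Since $k+2<d$, this cone is embedded and $f^{-1}C=a\sqcup b$.

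Take triangulations in which $f$ is simplicial and $C$ is a subcomplex. The second derived neighborhood $B$ of $C$ is a $d$-ball, because $C$ is collapsible. Its preimage is a regular neighborhood of $a\sqcup b$, so it is the union of a $p$-ball in $\Int\sigma$ and a $k$-ball in $\Int\tau$. The boundaries of these balls are disjointly embedded into $\partial B$. Regard the three balls as cones over their boundaries, and redefine $f$ conically on $f^{-1}B$. On $\sigma\sqcup\tau$ the new map identifies only one interior point of $\sigma$ with one interior point of $\tau$. After reparametrizing $\sigma$ and $\tau$, these points are the barycenters. Doing this for all marked pairs gives an embedding of $K_n$.
\end{proof}

\begin{proof}[Proof that $K_n$ PL embeds into $\R^d$]
Start with the map of Lemma \ref{l:ss}.a. Embed the summands $U_j,W_j,V_j$ into disjoint balls missing its image; this is possible since $p+2\le d$. Add the necks and the tubes along disjoint generic arcs. Embed the tower near a generic point of the image of $\Delta'$. We obtain a good map $f$ with one double point.

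Let $h,g_j\in H^p(X,\partial\Delta)$ be the classes of the cochains dual to $\alpha_{n+1},\gamma_j$. Let $s_j\in H^k(Y,\partial\Delta')$, $0\le j\le n$, be the class of the cochain dual to $\alpha'_{j+1}$. The class of a coherently oriented top simplex does not change across a face lying in exactly two top simplices. In particular, $[\nu_f]=\pm h\otimes s_0$. The faces lying in three top simplices give the following relations:

$\bullet$ in each $W_i$ the class of a simplex of $e'$ is twice the class of a simplex of $e$;

$\bullet$ the classes of $\alpha_j$ and $\beta_j$, $j\le n$, are $h+g_j$ and $th+g_j$;

$\bullet$ the class of $\gamma'_j$ is $s_{j-1}-s_j$.

Let $\nu$ be the cochain equal to $t^{j-1}$ on $\alpha_j\times\alpha'_j$, to $-t^{j-1}$ on $\beta_j\times\beta'_j$ and on $\gamma_j\times\gamma'_j$, and to zero on unmarked pairs. Then
\begin{align*}
[\nu]&=\sum_{j=1}^nt^{j-1}\Big((h+g_j)\otimes s_{j-1}-(th+g_j)\otimes s_j-g_j\otimes(s_{j-1}-s_j)\Big)+t^nh\otimes s_n\\
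&=\sum_{j=1}^n\big(t^{j-1}h\otimes s_{j-1}-t^jh\otimes s_j\big)+t^nh\otimes s_n=h\otimes s_0.
\end{align*}
By Lemma \ref{l:finger} either $\nu$ or $-\nu$ is the cochain of a good map. So Lemma \ref{l:pinch} applies.
\end{proof}

\section{Proof of Theorem \ref{t:weber}}\label{s:weber}

Let $L\subset\R^V$ be a $k$-complex. The map $(x,y)\mapsto x-y$ is injective on $\widetilde L$, because $x$ and $y$ are the positive and the negative parts of $x-y$. In this section we identify $\widetilde L$ with its image, so that equivariant maps become odd maps. For {\it any} distinct $x,y\in L$ we have
$$[x,y]:=\frac{2(x-y)}{\|x-y\|_1}\in\widetilde L.$$
So a map defined on $\widetilde L$ extends by positive homogeneity to all differences $x-y$, $x,y\in L$. We keep the same notation for the extension. By $\supp w\subset V$ we denote the set of non-zero coordinates of $w$.

A {\it formal embedding} is a triple $(L,T,\Phi)$. Here $T$ is a centrally symmetric triangulation subdividing the cells of $\widetilde L$, and $\Phi=(\Phi_1,\ldots,\Phi_d):\widetilde L\to\R^d-0$ is an odd map linear on the simplices of $T$. A coordinate $\Phi_j$ is {\it holonomic} if it is the restriction of a linear function on $\R^V$. If all coordinates are holonomic, then these linear functions form a linear embedding of $L$.

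The {\it height} of a reduced fraction $a/b$ is $\max\{|a|,|b|\}$. A formal embedding has {\it size at most $H$}, where $H\ge2$ is an integer, if

$\bullet$ $L$ and $T$ have at most $H$ simplices, and

$\bullet$ for every vertex $u$ of $T$ all coordinates of $u$ and $\Phi(u)$ are rational of height at most $H$.

In this case the coefficients of a holonomic coordinate may be taken of height at most $H$. Indeed, we may take them to be $\Phi_j(u-u_0)$, $u\in V$, for a fixed $u_0\in V$.

We use three elementary observations.

(H1) A bounded number of arithmetic operations turns numbers of height $H^{O(1)}$ into numbers of height $H^{O(1)}$. This covers solving linear systems of bounded size, and eliminating variables from bounded systems of linear inequalities. Note that every point of $L$ or $\widetilde L$ has $O(1)$ non-zero coordinates.

(H2) Take $O(1)$ points, each with $O(1)$ non-zero coordinates, of height $H^{O(1)}$. If their convex hull misses $0$, then its distance to $0$ is at least $H^{-O(1)}$. This follows from (H1) applied to the nearest point.

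(H3) Take a complex of $H^{O(1)}$ simplices, or products of two simplices, of bounded dimension. Cut all cells by a common family of $H^{O(1)}$ hyperplanes with coefficients of height $H^{O(1)}$. Then we get $H^{O(1)}$ cells, with vertices of height $H^{O(1)}$. The same holds for the derived subdivision, provided that the center of each cell is chosen as the average of a maximal affinely independent set of its vertices.

\begin{lemma}\label{l:gen}
Let $2d\ge3k+3$. Take a formal embedding $(L,T,\Phi)$ of size at most $H$ with $\Phi_1,\ldots,\Phi_{i-1}$ holonomic. Then $\Phi$ can be perturbed to a formal embedding of size $H^{O(1)}$, with these coordinates still holonomic, so that the map $G:=(\Phi_j)_{j\ne i}$ has the following properties.

(a) If $w\in\widetilde L$ and $G(w)=0$, then $|\supp w|\ge d+1$.

(b) If $x,y,y'\in L$, $y\ne x\ne y'$ and $G(x-y)=G(x-y')=0$, then $[x,y]=\pm[x,y']$.
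\end{lemma}

\begin{proof}
As parameters take the coefficients of $\Phi_j$ for $j<i$, and the values of $\Phi_j$ at one vertex from each opposite pair of vertices of $T$ for $j>i$. For $w\in\widetilde L$ and $j\ne i$ the value $\Phi_j(w)$ is a non-zero linear form in the $j$-th group of parameters.

If $w'\ne\pm w$, then the forms $\Phi_j(w)$ and $\Phi_j(w')$ are linearly independent. For $j<i$ this holds because $\|w\|_1=\|w'\|_1$. For $j>i$ note that no simplex of $T$ contains two opposite vertices. So the coefficients of $\Phi_j(w)$ are the signed barycentric coordinates of $w$ in $T$. They form a vector of $\ell_1$-norm $1$ that determines $w$.

Fix simplices $\sigma,\tau,\tau'$ of $L$ and $\alpha,\alpha'$ of $T$. Consider the triples $(x,y,y')\in\sigma\times\tau\times\tau'$ such that $[x,y]\in\alpha$, $[x,y']\in\alpha'$ and $[x,y]\ne\pm[x,y']$. They form a semialgebraic set of dimension at most $3k$. For each triple, $G(x-y)=G(x-y')=0$ is a system of $2d-2>3k$ independent linear equations on the parameters. Hence the set $Z$ of parameters for which some such triple violates (b) has empty interior.

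The set $Z$ involves $O(1)$ parameters. It is defined by a first-order formula of bounded length, with the coordinates of the vertices of $\alpha,\alpha'$ as constants. By the Tarski--Seidenberg theorem, $Z$ is defined by sign conditions on $O(1)$ polynomials of degree $O(1)$. Since $Z$ has empty interior, the product of the non-zero ones among them vanishes on $Z$.

If (a) fails, then $G$ has a zero on a simplex of $T$ of dimension at most $d-2$. Each point of this simplex gives $d-1$ independent equations, so the same argument applies.

Multiply the polynomials obtained for all choices of simplices. We get a non-zero polynomial of degree at most $m=H^{O(1)}$, outside whose zero set (a) and (b) hold. By (H2) there is a rational $\eta>0$ of height $H^{O(1)}$ such that changing each parameter by at most $\eta$ creates no zeros of $\Phi$. Allow each parameter to increase by one of $0,\eta/m,2\eta/m,\ldots,\eta$. A non-zero polynomial of degree at most $m$ does not vanish on the whole of this grid. A grid point where it does not vanish is as required.
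\end{proof}

For $\Phi$ as in Lemma \ref{l:gen} put
$$Z_\pm:=\{w\in\widetilde L: G(w)=0,\ \pm\Phi_i(w)>0\},\qquad A_\pm:=\{x\in L:[x,y]\in Z_\pm\text{ for some }y\in L-x\}.$$
Since $\Phi$ has no zeros on $\widetilde L$, the sets $Z_+$ and $Z_-=-Z_+$ are compact and partition the zero set of $G$ in $\widetilde L$.

\begin{lemma}\label{l:sep}
We have $A_-\cap\Cl A_+=A_+\cap\Cl A_-=\emptyset$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the first intersection. Suppose that $[x,y']\in Z_-$, $[x_m,y_m]\in Z_+$ and $x_m\to x$. Passing to a subsequence, we may assume that $y_m\to y$, that all $x_m$ lie in one simplex $\sigma$, and that all $y_m$ lie in one simplex $\tau$.

{\it Case $y\ne x$.} Then $[x,y]\in Z_+$. So $[x,y]=-[x,y']$ by Lemma \ref{l:gen}.b. Thus $x$ is an interior point of the segment $yy'$ in $\R^V$. All coordinates of $y$ and $y'$ are non-negative, so $\supp y\subset\supp x$. Hence $|\supp[x,y]|\le k+1$, contrary to Lemma \ref{l:gen}.a.

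{\it Case $y=x$.} By Lemma \ref{l:gen}.a the simplices $\sigma$ and $\tau$ together have at least $d+1$ vertices. Since $x\in\sigma\cap\tau$, we get $|\supp x|\le2k+1-d$. Hence $|\supp[x,y']|\le3k+2-d<d+1$, again contrary to Lemma \ref{l:gen}.a.
\end{proof}

\begin{lemma}\label{l:step}
Under the assumptions of Lemma \ref{l:gen} there is a formal embedding $(L',T',\Phi')$ of size $H^{O(1)}$ with $\Phi'_1,\ldots,\Phi'_i$ holonomic. Here $L'$ is a subdivision of $L$ whose vertices have height $H^{O(1)}$ in $\R^V$.
\end{lemma}

\begin{proof}
Perturb $\Phi$ by Lemma \ref{l:gen}.

{\it The subdivision $L'$.} For simplices $\sigma,\tau$ of $L$ and $\alpha$ of $T$ consider the convex polytope
$$\{(x,y)\in\sigma\times\tau:\ x-y\in\Cone\alpha,\ G(x-y)=0\}.$$
Here $\Cone\alpha$ is the set of non-negative multiples of points of $\alpha$. The part of this polytope where $x\ne y$ is convex, and is either empty or dense. The sign of $\Phi_i(x-y)$ is constant on this part. So each of $\Cl A_+$ and $\Cl A_-$ is a union of projections of some of these polytopes to the first factor.

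By (H1) each projection is defined in $\sigma$ by $O(1)$ linear inequalities of height $H^{O(1)}$. Regard these as inequalities on $\R^V$, and cut $L$ by all the corresponding hyperplanes. Then $\Cl A_\pm$ become unions of cells. Let $L'$ be the derived subdivision given by (H3).

{\it The new coordinate.} Define a function $\varphi$, linear on the simplices of $L'$, as follows. At the center of a cell its value is $+1$ if the cell lies in $\Cl A_+$ but not in $\Cl A_-$, is $-1$ in the opposite situation, and is $0$ otherwise.

Let $x\in A_+$, and let $c$ be the smallest cell containing $x$. Then $c\subset\Cl A_+$, while $c\not\subset\Cl A_-$ by Lemma \ref{l:sep}. So $\varphi$ is $1$ at the center of $c$ and is non-negative at the centers of its faces. Hence $\varphi(x)>0$. In the same way $\varphi<0$ on $A_-$.

{\it The map $\Phi'$.} Let $V'$ be the vertex set of $L'$. Let $\pi:\R^{V'}\to\R^V$ be the linear map taking each vertex to its position in $L$. Regard $\varphi$ as a linear function on $\R^{V'}$. For $w\in\widetilde{L'}$ put
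$$\Phi'_i(w):=\varphi(w)\qquad\text{and}\qquad\Phi'_j(w):=\Phi_j(\pi w)\quad\text{for }j\ne i.$$
This map is odd, and its first $i$ coordinates are holonomic. The point $w$ corresponds to a pair of distinct points $x,y\in L$, and $\pi w=x-y$. Suppose that $G(x-y)=0$. Then one of $x,y$ lies in $A_+$ and the other in $A_-$. So $\Phi'_i(w)=\varphi(x)-\varphi(y)\ne0$. Thus $\Phi'$ has no zeros.

{\it The triangulation $T'$.} Each cone $\Cone\alpha$ is defined by sign conditions on the coordinates of $\R^V$ and on $O(1)$ further linear functions. Each of these functions has $O(1)$ non-zero coefficients, of height $H^{O(1)}$. Compose the coordinates and all these functions with $\pi$, and cut $\widetilde{L'}$ by the zero sets. The resulting subdivision is centrally symmetric. Each of its cells is mapped by $\pi$ into one cone $\Cone\alpha$, so $\Phi'$ is linear on the cell. Let $T'$ be the derived subdivision given by (H3), with the centers chosen symmetrically. The bound on the size follows from (H1) and (H3).
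\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weber}]
Put $\Lambda:=2\Lambda_d K$, and take an equivariant map $\Psi:\widetilde K\to S^{d-1}$ that is $\Lambda$-Lipschitz on the cells. After $O(\log\Lambda)$ barycentric subdivisions of $\widetilde K$ we obtain a triangulation $T$ such that the $\Psi$-image of each simplex has diameter less than $1/4$. At the vertices of $T$ replace $\Psi$, in an odd way, by rational vectors of height $O(1)$ within distance $1/4$. The linear extension is $1/2$-close to $\Psi$, so it has no zeros. This gives a formal embedding of size $(N\Lambda)^{O(1)}$.

Apply Lemma \ref{l:step} for $i=1,\ldots,d$. We obtain a subdivision $L$ of $K$ and a formal embedding of size at most $H=(N\Lambda)^{O(1)}$ whose coordinates are all holonomic. It is the restriction of a linear map $f$, and $f$ embeds $L$.

It remains to bound the distortion. Let $\pi$ be the linear map taking the vertices of $L$ to their positions in $K$. By (H1) these positions have height $H^{O(1)}$. Neither $f$ nor $\pi$ vanishes on $\widetilde L$. So by (H2) both $|f|$ and $|\pi|$ lie between $H^{-O(1)}$ and $H^{O(1)}$ on $\widetilde L$. The same then holds for the ratio
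$$\frac{|f(x)-f(y)|}{|\pi(x)-\pi(y)|}=\frac{|f[x,y]|}{|\pi[x,y]|},\qquad x,y\in L,\ x\ne y.$$
Hence the embedding $f\circ\pi^{-1}$ of $K$ has distortion $H^{O(1)}$.
\end{proof}

\section{Proofs of Theorem \ref{t:lip} and Corollary \ref{c:equiv}}\label{s:lip}

In this section $d\ge k+2$, so $\dim\widetilde K\le2k\le2d-4$. We need two known results.

$\bullet$ The group $\pi_m(S^{d-1})$ is finite for $d\le m\le2d-4$ \cite{Se51}.

$\bullet$ For $d-1\le m\le2d-5$ and $\Lambda\ge1$, every null-homotopic $\Lambda$-Lipschitz map $S^m\to S^{d-1}$ extends to an $O(\Lambda)$-Lipschitz map of the unit ball. This is a special case of \cite[Theorem B]{CDMW}.

The cells of $\widetilde K$ have $O(1)$ isometry types, so the second result applies to them as well.

Define a reference map on the $(d-1)$-skeleton of $\widetilde K$. Send the barycenter of each $j$-cell to plus or minus the $(j+1)$-th basis vector of $\R^d$, with opposite signs for opposite cells. Extend linearly over the barycentric subdivision to a map $\Phi_0$, and put $\Psi_0:=\Phi_0/|\Phi_0|$. This map is equivariant and $O(1)$-Lipschitz on the cells.

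Call an equivariant map $\Psi:\widetilde K\to S^{d-1}$ {\it normalized} if $\Psi=\Psi_0$ on the $(d-2)$-skeleton. Since $S^{d-1}$ is $(d-2)$-connected, every equivariant map is equivariantly homotopic to a normalized one. Equivariant maps are the same as sections of an $S^{d-1}$-bundle over $B:=\widetilde K/\Z_2$. Below, cochains on $B$ have coefficients in the local system $\pi_{d-1}(S^{d-1})\cong\Z$ of this bundle. For a normalized $\Psi$ let $c(\Psi)\in C^{d-1}(B)$ be the difference cochain of $\Psi$ and $\Psi_0$. Denote by $\|c\|$ the largest absolute value of $c$ on a cell.

\begin{lemma}\label{l:control}
If $\Psi$ is normalized, then $\Lambda_d K=O(1+\|c(\Psi)\|)$.
\end{lemma}

\begin{proof}
Put $\Lambda:=1+\|c(\Psi)\|$. By induction on $m\ge d-1$ we deform $\Psi$ equivariantly to a map that is $O(\Lambda)$-Lipschitz on the cells of dimension at most $m$. By the homotopy extension property, it suffices to deform $\Psi$ relative to the boundary on one $m$-cell $e$ from each opposite pair.

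For $m=d-1$ the map $\Psi|_e$ is homotopic, relative to $\partial e$, to the connected sum of $\Psi_0|_e$ and a self-map of $S^{d-1}$ of degree $\pm c(\Psi)(e)$. This sum can be taken $O(\Lambda)$-Lipschitz.

For $m\ge d$ the map $\Psi|_{\partial e}$ is null-homotopic and $O(\Lambda)$-Lipschitz. So it has an $O(\Lambda)$-Lipschitz extension to $e$. This extension differs from $\Psi|_e$ by an element of the finite group $\pi_m(S^{d-1})$. Correct it by a connected sum with one of finitely many fixed Lipschitz representatives, rotated to match the base point.
\end{proof}

\begin{lemma}\label{l:mult}
There is a positive integer $Q=Q(k,d)$ with the following property. For every normalized $\Psi$ and every cocycle $z\in C^{d-1}(B)$ there is a normalized $\Psi'$ such that $c(\Psi')=c(\Psi)+Qz$.
\end{lemma}

\begin{proof}
Use the section $\Psi$ as the base point in each fiber. Change $\Psi$ on each $(d-1)$-cell $e$ by a connected sum with a map of degree $z(e)$. Since $z$ is a cocycle, the new section extends over the $d$-skeleton of $B$.

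Suppose that $d\le m<2k$ and that $s$ is a section over the $m$-skeleton, equal to $\Psi$ over the $(d-2)$-skeleton. Put $q:=|\pi_m(S^{d-1})|$. We construct a section over the $(m+1)$-skeleton whose difference cochain with $\Psi$ is $q$ times that of $s$.

Consider the fiberwise wedge and the fiberwise product of $q$ copies of our bundle. The inclusion $\bigvee S^{d-1}\to\prod S^{d-1}$ induces isomorphisms of homotopy groups in dimensions up to $2d-4$. So the section $(s,\ldots,s)$ of the product can be deformed into the wedge, relative to the $(d-2)$-skeleton. Compose the result with the folding map of the wedge to the sphere. In these dimensions the folding map induces the sum $\pi_j(S^{d-1})^q\to\pi_j(S^{d-1})$. Hence the difference with $\Psi$ on each $(d-1)$-cell is multiplied by $q$. The obstruction in $\pi_m(S^{d-1})$ to extending over an $(m+1)$-cell is also multiplied by $q$, so it vanishes.

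Thus we can take $Q:=\prod_{m=d}^{2k-1}|\pi_m(S^{d-1})|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lip}]
Take a normalized $\Psi$, and put $c:=c(\Psi)$. Let $A$ be the matrix of the coboundary operator $C^{d-1}(B)\to C^d(B)$. It has at most $N^2$ columns. A $d$-cell has at most $d+2$ facets, so each row has $\ell_1$-norm at most $d+2$. Hence all minors of $A$ are at most $P:=(d+2)^{N^2}$ in absolute value.

The degree of $\Psi$ on the boundary of each $d$-cell is zero. So, up to sign, the entries of $Ac$ are the degrees of $\Psi_0$ on these boundaries. They are $O(1)$.

Choose a non-singular square submatrix of $A$ of the largest size, and let $a$ be its determinant (if $A=0$, put $a:=1$). Call its columns {\it basic}. For each non-basic column, Cramer's rule gives an integer vector in $\ker A$ whose entry in that column is $a$ and whose other non-basic entries are zero. By Lemma \ref{l:mult} we may add to $c$ any integer combination of these vectors multiplied by $Q$. So we may assume that all non-basic entries of $c$ are at most $Q|a|\le QP$ in absolute value.

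The basic entries are determined by the non-basic ones and by $Ac$. By Cramer's rule they are $O(N^2P^2)$. Hence $\|c\|\le2^{O(N^2)}$, and the theorem follows from Lemma \ref{l:control}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:equiv}]
Theorem \ref{t:weber} bounds $\rc_d K$ and $\dist_d K$ in terms of $N\Lambda_d K$. The Gauss map shows that $\Lambda_d K=O(\dist_d K)$. Since $N\le R:=\rc_d K$, it remains to prove that $\Lambda_d K=O(R^2)$.

Take an embedding $f$ linear on a subdivision with $R$ simplices, and put $\Phi(x,y):=f(x)-f(y)$. After a generic rotation of $f$, the vectors $\Phi$ and $\Phi_0$ have opposite directions nowhere on the $(d-2)$-skeleton of $\widetilde K$. So the homotopy $(1-s)\Phi+s\Phi_0$ on this skeleton deforms the Gauss map to a normalized map $\Psi$.

Up to sign, $c(\Psi)(e)$ is the degree of the map $\partial(e\times[0,1])\to\R^d-0$ given by the same formula. Its domain is a union of $O(R^2)$ convex polytopes, on each of which the map is polynomial of degree at most two. A generic ray from $0$ has $O(1)$ preimages in each of them. Hence $\|c(\Psi)\|=O(R^2)$, and Lemma \ref{l:control} applies.
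\end{proof}

{\it An asterisk indicates a book or a survey.}

\end{document}
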